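\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Transfer over quartic extensions]{Generic Transfer from $\GSp(4)$ to $\GL(4)$\\ over Quartic Extensions}
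\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generic spectrum of $\GSp(4)$ over a number field transfers to $\GL(4)$ over every extension of degree at most four, normal or not, and we describe the transfer. We deduce non-normal base change for $\GSp(4)$ and the analytic continuation of new twisted spinor $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $K/k$ be a finite extension of number fields. The embedding of $\GSp(4,\C)$ in $\GL(4,\C)$, repeated once for each $k$-embedding of $K$, defines an $L$-homomorphism from $\GSp(4)$ to $\mathrm{Res}_{K/k}\GL(4)$. Automorphic representations of $\GSp(4,\A_k)$ should therefore transfer to $\GL(4,\A_K)$. Asgari and Shahidi \cite[Theorem 2.4]{AS} proved this for the generic spectrum when $K=k$. We extend their theorem as follows (cf.\ Theorem \ref{main}).

\smallskip
{\it Let $K/k$ be any extension of degree at most four. Every globally generic unitary cuspidal representation $\pi$ of $\GSp(4,\A_k)$ has a unique transfer $\Pi_K$ to $\GL(4,\A_K)$. It is an isobaric sum of unitary cuspidal representations, its central character is $\omega_K^2$, and $\Pi_K\simeq\wt\Pi_K\otimes\omega_K$. Here $\omega_K$ is the central character of $\pi$ composed with the norm.}
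\smallskip

The result extends to towers of such extensions. Since maximal subgroups of solvable groups have prime power index, this covers every extension with solvable Galois closure whose degree divides $12$. We also give a cuspidality criterion for $\Pi_K$. In Section \ref{apps} we deduce base change from $\GSp(4,\A_k)$ to $\GSp(4,\A_K)$, a weak transfer for non-generic representations, and the continuation of the spinor $L$-function over $K$ twisted by any cusp form on $\GL(m,\A_K)$.

For $K=k$ much more is now known. The transfer is compatible with the local Langlands correspondence at all places \cite{GT}, and a weak transfer exists without genericity \cite{CFK}. Gee and Ta\"ibi \cite{GeT} proved Arthur's classification for $\GSp(4)$; see \cite{HD} for the weighted fundamental lemma on which it rests. Cyclic base change \cite{AC} carries the transfer to any $K$ that is reached from $k$ by cyclic steps. For non-normal cubic extensions, Jacquet, Piatetski-Shapiro and Shalika proved automorphic induction of characters \cite{JPSS1}, which gives base change in ranks two and three \cite{JPSS2}. For quartic extensions with group $A_4$, induction of characters and its consequences for base change appear in recent work of Wang on three-dimensional Artin representations \cite{Wang}; see also Martin \cite{Ma}. To our knowledge, the transfer in rank four was not known for quartic fields without a quadratic subfield. These fields are our main concern. We treat cubic fields at the same time because the group $S_4$ requires them.

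The converse theorem for $\GL(4)$ reduces the problem to inducing cusp forms on $\GL(2,\A_K)$ down to $k$. For cyclic $K/k$ one does this by twisting the trace formula by a class field character, as in \cite{Ka}. An $A_4$-quartic field has no such character. We use instead a tetrahedral representation $\rho$, and split it place by place into two characters $\mu,\nu$ of the ideles which are \emph{not} automorphic. With these we twist the geometric side of a trace formula of Jacquet--Rallis type \cite{JR}. By Langlands' theorem \cite{La}, $\rho$ is automorphic over every extension of $k$. This substitutes for Poisson summation and shows that the twisted sum vanishes whenever the automorphic kernel does. On the other hand, a limit of the sum is the Jacquet--Zagier trace formula \cite{JZ} for $\GL(2)$ over $K$. The multipliers of \cite{BLZZ} then finish the argument. The idea of detecting induced forms by a limit of trace formulas comes from Langlands' ``beyond endoscopy'' as carried out by Venkatesh \cite{Ve}. The passage from $A_4$ to $S_4$ adapts an argument of Tunnell \cite{Tu}.

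The full conjecture concerns arbitrary $K/k$, and we do not prove it. Our method needs a two-dimensional projective representation of the Galois group, and it does not reach a general quintic field. We also do not determine $\Pi_K$ at the finite places where $\pi$ or $K/k$ is ramified.

\section{Main Result}

Write $\A=\A_k$, and fix a non-trivial character $\psi$ of $k\bs\A$. Additive measures are self-dual. We call a representation of $\GL(n,\A)$ \emph{unitary isobaric} if it is an isobaric sum of unitary cuspidal representations. Such a representation is fully induced and locally generic, and it is the only automorphic representation in its near equivalence class \cite{JS}. We freely use base change, descent and induction for cyclic extensions of prime degree \cite{AC,He}, and the local Langlands correspondence for $\GL(n)$. If $P$ and $Q$ are integral combinations of unitary cuspidal representations, let $\langle P,Q\rangle$ be the order of the pole of the partial $L$-function of $P\times\wt Q$ at $s=1$. The unitary cuspidal representations are orthonormal for this pairing \cite{JS,Sh}.

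Let $\Pi$ be unitary isobaric. A \emph{base change} of $\Pi$ to $K$ is a unitary isobaric $\Pi_K$ whose parameter at $w\mid v$ is the restriction of that of $\Pi_v$, whenever $v$ is archimedean or unramified for both $\Pi$ and $K/k$. A \emph{transfer} of $\pi$ to $\GL(4,\A_K)$ is an automorphic representation related in the same way to the four-dimensional parameters of $\pi$.

Until Section \ref{bc}, $K/k$ is a non-normal extension of degree $d=3$ or $4$, whose Galois closure $L$ has group $\Gamma=S_3$ or $A_4$ respectively. The group $C=\Gal(L/K)$ is cyclic of order $\ell=d-1$. We have $L=Kk_0$, where $k_0/k$ is cyclic of degree $\ell$ and $L/k_0$ is abelian. An element $\ne1$ of $\Gamma$ has one fixed point on $\Gamma/C$ if it generates a conjugate of $C$, and none otherwise. Its other orbits have length equal to its order. We call an unramified place $v$ \emph{special} if its Frobenius generates a conjugate of $C$. Above a special place, $K$ has exactly one place $w_0$ of degree one. Among the places of $K$ above unramified places, these $w_0$ are the only ones that do not split in $L$.

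Let $\tau$ be a unitary cuspidal representation of $\GL(r,\A_K)$ with $r\le2$, and put $n=dr$. Let $\sigma=\sigma(\tau)$ be the irreducible admissible representation of $\GL(n,\A)$ whose local parameters are induced from those of $\tau$. Most of our work goes into the following statement.

\begin{prop}\label{AI}
There is a unitary isobaric representation $\AI(\tau)$ which agrees with $\sigma(\tau)$ at almost all places.
\end{prop}

\subsection{A reduction}\label{red}

\begin{lem}\label{local}
Suppose that $\sigma$ is nearly equivalent to an automorphic representation. Then $\AI(\tau)$ exists, its base change to $k_0$ is induced from $\tau_L$, and $\AI(\tau)_v\simeq\sigma_v$ if $v$ splits completely in $L$. If all archimedean places split completely in $L$, then $\AI(\tau)_v$ and $\sigma_v$ have the same $L$- and $\epsilon$-factors at every $v$, as do their contragredients. In that case they are isomorphic whenever $\sigma_v$ is unramified.
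\end{lem}

\begin{proof}
Let $\sigma'$ be the isobaric representation nearly equivalent to $\sigma$. By strong multiplicity one its base change to $k_0$ is induced from $\tau_L$. This gives the first three assertions. The central characters of $\sigma$ and $\sigma'$ are equal, since both are automorphic.

Given a finite place $v$, take a Hecke character $\xi$ which is trivial at $v$ and highly ramified at the other finite places where $\sigma$ and $\sigma'$ differ. Compare the functional equations of $L(s,\sigma'\otimes\xi)$ and $L(s,\tau\otimes\xi_K)$. Stability of local factors \cite{De} gives $\gamma(s,\sigma'_v,\psi_v)=\gamma(s,\sigma_v,\psi_v)$. The $L$-factors involved have their poles in $\Re s<1/2$, so they are determined by the $\gamma$-factors.
\end{proof}

The next lemma is a variant of the descent argument of \cite{Ra}.

\begin{lem}\label{descent}
Let $F_0/F$ be cyclic of prime degree and unramified outside a finite set $S$ containing the archimedean places. Let $\phi=(\phi_w)_{w\notin S}$ be a family of unramified parameters. Say that $\phi$ is automorphic over $F'$ if its restrictions are the parameters, at all places not above $S$, of a unitary isobaric representation over $F'$.

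Assume that $\phi$ is automorphic over $F_0$. Assume also that, for every finite set $S_1$ disjoint from $S$, it is automorphic over a cyclic extension $F'/F$ of prime degree which is split at $S_1$ and ramified at some place outside $S$. Then $\phi$ is automorphic over $F$.
\end{lem}

\begin{proof}
Let $P_0$ be the representation over $F_0$. It is Galois invariant. Its descents to $F$ are obtained by inducing one member of each free orbit of cuspidal constituents, and choosing one of the $[F_0:F]$ descents of each invariant constituent. So there are finitely many.

The extension $F_0F'/F_0$ is ramified at a place where $P_0$ is unramified. Hence the distinct constituents of $P_0$ stay cuspidal and distinct over $F_0F'$. The representation over $F'$ is therefore the base change of a descent of $P_0$, and this descent has parameter $\phi_w$ for $w\in S_1$. By finiteness, one descent works for all $S_1$.
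\end{proof}

Embed $\Gamma$ in $\mathrm{PGL}(2,\C)$. By a theorem of Tate, this embedding lifts to a two-dimensional Artin representation $\rho$ over $k$. Fix a $k$-basis of $K$. Let $S$ be a finite set of places containing the archimedean ones and those of residue characteristic at most $7$. We take it so large that outside $S$ both $\rho$ and $\tau$ are unramified and the basis is an integral basis.

For $v\in S$, the field cut out by $\rho_v$ is reached from $k_v$ by a tower of cyclic steps of prime degree. Run through these steps one at a time. By the Grunwald--Wang theorem, each step is realized at all places above $v$ by a global cyclic extension of the same degree. We can make this extension split at the other places above $S$, split at any further finite set of places, and ramified at one more place. The last condition keeps $\tau$ cuspidal and $\Gamma$ unchanged. We now use induction on the number of remaining steps. Lemma \ref{descent} gives the inductive step, and Lemma \ref{local} gives agreement at all places outside $S$ when no step remains. So we may assume that
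\begin{equation}\label{split}
\rho_v\text{ is trivial for all }v\in S.
\end{equation}

We prove Proposition \ref{AI} first for $r=1$ and then for $r=2$. Through Section \ref{end} we assume \eqref{split}, and we suppose for a contradiction that \emph{$\sigma$ is not nearly equivalent to any automorphic representation.}

\subsection{A summation formula}

Write $\rho_K=\chi\oplus\chi'$. Then $\eta=\chi'/\chi$ has order $\ell$ and cuts out $L/K$. We have $\tau\not\simeq\tau\otimes\eta$, since otherwise $\tau$ would be induced from $L$ and $\sigma$ would be automorphic.

At every place we can write $\rho_v=\mu_v\oplus\nu_v$. If $v$ is special, we label the characters so that $\nu_v=\chi_{w_0}$. Elsewhere we label them arbitrarily. Put $\mu=\prod\mu_v$, $\nu=\prod\nu_v$ and $\kappa=\mu/\nu$. These are unitary characters of $\A^\times$, and they need not be trivial on $k^\times$. A subscript $E$ will denote composition with the norm from $E$. The representation $\rho$ is scalar at all places of $K$ other than the $w_0$. Hence
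\begin{equation}\label{chars}
\mu\nu=\det\rho,\qquad \nu_K=\chi,\qquad\mu_K=\chi',\qquad\kappa_K=\eta ,
\end{equation}
and these four characters are automorphic.

Let $E$ be an \'etale $k$-algebra. On $\A_E^\times$ use the product of the measures $\zeta_w(1)\,dt/|t|$, omitting the zeta factors at infinity. For $\varphi\in\cS(\A_E^2)$ put
\begin{gather*}
\theta_E(\varphi)=\sum_{\alpha\in E^\times}\int_{\A_E^\times}\varphi(\alpha t,t^{-1})\,\mu_E(\alpha t)\,\nu_E(t^{-1})\,d^\times t,\\
\hat\varphi(x,y)=\iint\varphi(u,u^*)\,\psi(\tr_{E/k}(yu+u^*x))\,du\,du^* .
\end{gather*}
We say that $\varphi$ is \emph{regular} at a finite place $v$ of $k$ if $x_vy_v\in E_v^\times$ on its support.

\begin{lem}\label{poisson}
Let $E$ be a field.
\begin{itemize}
\item[(a)] If $\rho_E$ is irreducible, or if $\varphi$ and $\hat\varphi$ are both regular at some $v$, then $\theta_E(\varphi)=\theta_E(\hat\varphi)$.
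\item[(b)] If $E$ contains $K$ but not $L$, and $\varphi$ is regular at some $v$, then
\[\theta_E(\varphi)=\theta_E(\hat\varphi)+b_E(\varphi)+b'_E(\varphi).\]
Here $b_E(\varphi)$ is the value at $s=1$ of the entire function
\[\int_{\A_E^\times}\Big(\int_{\A_E}\varphi(x,y)\,dy\Big)\eta_E(x)|x|^s\,d^\times x .\]
The functional $b'_E$ is defined in the same way, with $x$ and $y$ interchanged and $\eta^{-1}$ in place of $\eta$.
\end{itemize}
\end{lem}

\begin{proof}
For a unitary Hecke character $\xi$ of $E$, trivial on $\R_{>0}$, put
\[Z(s,\xi,\varphi)=\iint\varphi(x,y)\mu_E(x)\nu_E(y)\xi(xy)|xy|^s\,d^\times x\,d^\times y .\]
Locally this is a double Tate integral. So it is the complete $L$-function $L(s,\rho_E\otimes\xi)$ times an entire function. The local functional equations, together with the functional equation of this $L$-function, give
\[Z(s,\xi,\varphi)=Z(1-s,(\xi\det\rho_E)^{-1},\hat\varphi).\]
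Fourier inversion on $E^\times\bs\A_E^\times$ gives
\[\theta_E(\varphi)=\frac1{\mathrm{vol}(E^\times\bs\A_E^1)}\sum_\xi\frac1{2\pi i}\int_{\Re s=2}Z(s,\xi,\varphi)\,ds .\]
Only $\xi$ of bounded finite conductor occur. The archimedean integrals decay rapidly in $\Im s$ and $\xi_\infty$, while the finite $L$-functions grow polynomially. So we may move to $\Re s=-1$, and $\theta_E(\varphi)-\theta_E(\hat\varphi)$ is a sum of residues.

If $\rho_E$ is irreducible, it is dihedral or tetrahedral, and there are no poles by \cite{La}. Otherwise the $L$-function has poles only at $s=0$ and $s=1$. Their order is the multiplicity of the trivial character in $\rho_E\otimes\xi$. If $\varphi$ is regular at $v$, its local integral at $v$ is entire, while the local $L$-factor has a pole of at least that order at $s=0$. So $Z$ is holomorphic at $0$. Likewise, regularity of $\hat\varphi$ removes the pole at $1$. This proves (a). In (b) there remain simple poles at $s=1$ for $\xi^{-1}=\chi_E$ and $\xi^{-1}=\chi'_E$. By \eqref{chars} and Tate's residue formula, they contribute $b_E$ and $b'_E$.
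\end{proof}

For a product of fields we apply the lemma one factor at a time. A Fourier transform in one factor does not affect regularity in another. Hence the second case of (a) holds for all \'etale $E$.

\subsection{A vanishing theorem}

Put $G_m=\GL(m)$ and $G=G_n$, and embed $G_{m-1}$ in the upper left corner of $G_m$. Let $X_m$ be the variety of triples $z=(B,x,y)$, with $B\in G_m$, $x$ a column and $y$ a row. The group $G_m$ acts by $z\cdot h=(h^{-1}Bh,h^{-1}x,yh)$. Put
\[\Delta^+(B,x)=\det(x,Bx,\dots,B^{m-1}x),\qquad\Delta^-(B,y)=\Delta^+({}^tB,{}^ty).\]
Call $z$ \emph{regular} if $\Delta^+\Delta^-\ne0$. A regular point has trivial stabilizer. For regular $z\in X_m(k)$ put $\Lambda(z)=\mu(\Delta^+)\nu(\Delta^-)$. Then $\Lambda(z\cdot h)=\Lambda(z)\kappa(\det h)^{-1}$. For $\Psi\in\cS(X_n(\A))$ define
\[\Theta(\Psi)=\sum_{z\in X_n^{\rm reg}(k)/G(k)}\Lambda(z)\int_{G(\A)}\Psi(z\cdot h)\,\kappa(\det h)^{-1}dh .\]

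Let $e$ and $e^*$ be the last standard column and row. For $z'=(B,u,u^*)\in X_{m-1}$ and non-zero scalars $a,c$, put
\[\iota_{a,c}(z')=\big(n(u)\diag(B,a)\bar n(u^*),\,e,\,ce^*\big)\in X_m,\]
where $n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $\bar n(u^*)=\left(\begin{smallmatrix}1&0\\u^*&1\end{smallmatrix}\right)$. This map identifies the $G_{m-1}$-orbits in $X_{m-1}$ with the $G_m$-orbits on which $yx=c$ and $yBx=ac$. Column and row operations give
\[\Delta^+(\iota_{a,c}z')=\pm a^{m-1}\Delta^+(z'),\qquad\Delta^-(\iota_{a,c}z')=\pm c^ma^{m-1}\Delta^-(z'),\]
with the same sign in both. So $\iota_{a,c}z'$ is regular if and only if $z'$ is. Since $\mu\nu$ is automorphic, for rational data we get
\begin{equation}\label{key}
\Lambda(\iota_{a,c}z')=\nu(c)^m\Lambda(z').
\end{equation}
The argument rests on the fact that this does not depend on $a$.

We define functions $\Psi_m(z,h)$ on $X_m(\A)\times G(\A)$, for $0\le m\le n$. They depend on parameters $a_j,c_j\in k^\times$ for $m<j\le n$, which we write collectively as $a,c$. Start with $\Psi_n(z,h)=\Psi(z\cdot h)$, and put
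\begin{gather*}
\Psi^\flat_{m-1}(z',h)=\Psi_m(\iota_{a_m,c_m}z',h),\\
\Psi_{m-1}((B,x,y),h)=\iint\Psi^\flat_{m-1}((B,u,u^*),h)\,\psi(yu+u^*x)\,du\,du^* .
\end{gather*}
These satisfy $\Psi_m(z\cdot h_0,h)=\Psi_m(z,h_0h)$ for $h_0\in G_m(\A)$. Put
\[\Theta(\Psi_m)=\sum_{a,c}\ \prod_{j>m}\nu(c_j)^j\sum_{z\in X_m^{\rm reg}(k)/G_m(k)}\Lambda(z)\int_{G(\A)}\Psi_m(z,h)\kappa(\det h)^{-1}dh,\]
and define $\Theta(\Psi_m^\flat)$ in the same way. Here $X_0$ is a point and $\Lambda=1$ on it.

For estimates we use the usual adelic norm $\|\cdot\|$ on a variety embedded as a closed subset of affine space. A Schwartz function has \emph{level} $N$ if, in the finite variables, it is supported on points with coordinates in $N^{-1}\widehat\cO$ and depends only on these coordinates modulo $N\widehat\cO$. Its \emph{seminorms} are the archimedean Schwartz seminorms, maximized over the finite variables.

\begin{lem}\label{conv}
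The functions $\Psi_m$ and $\Psi^\flat_m$ on the affine variety $Y_m=(X_m\times G)/G_m$ decay faster than any power of $\|(a,c)\|$ and of the norm of the point. The expressions $\Theta(\Psi_m)$ and $\Theta(\Psi^\flat_m)$ converge absolutely.
\end{lem}

\begin{proof}
We show by descending induction that the level is at most a power of $\|(a,c)\|$, and that every seminorm decays faster than any power of $\|(a,c)\|$.

The passage from $\Psi_m^\flat$ to $\Psi_m$ is a Fourier transform along the fibres of a fixed vector bundle. For a function of level $N$, it costs a power of $N$ in the level and in each seminorm.

The map $\iota_{a_m,c_m}$ induces a closed immersion $Y_{m-1}\to Y_m$. Pulling back costs a power of $N\|(a_m,c_m)\|$ in the level, and a power of $\|(a_m,c_m)\|$ in each seminorm. On the image, the regular functions $yx$ and $yBx$ take the values $c_m$ and $a_mc_m$. So the pullback vanishes unless their denominators are bounded by a power of $N$, and it gains any negative power of their archimedean size. These two quantities bound $\|(a_m,c_m)\|$ polynomially. The powers of $N$ are absorbed by the decay in the earlier parameters. This proves the first assertion.

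Represent each regular orbit by the point $z$ for which $B$ is a companion matrix and $x$ is the first basis vector. Then $z$ and $h$ are polynomial functions of the point $p=(z,h)\in Y_m$ and of $(\Delta^+\Delta^-)^{-1}$. A non-zero element of $k$ has the same height as its inverse. Hence $\|z\|\,\|h\|$ is bounded by a power of $\|p\|$ when $z$ is rational, and convergence follows.
\end{proof}

The construction of $\Psi_m$ also makes sense at a single finite place $v$, with $a_j,c_j\in k_v^\times$. We call $\Psi_v$ \emph{good} if, for $1\le m\le n$ and all $h,a,c$, every point $(B,x,y)$ in the support of $\Psi_{v,m}(\cdot,h)$ has the following properties: it is regular, $yx\neq0$, $yBx\ne0$, and if $m<n$ then $B$ has distinct eigenvalues.

\begin{prop}\label{vanish}
Let $\Psi=\Psi_v\otimes\Psi^v$ with $\Psi_v$ good. Suppose that
\[\sum_{\gamma\in G(k)}\Psi(h_1^{-1}\gamma h_2,x,y)=0\]
for all adelic $h_1,h_2,x,y$. Then $\Theta(\Psi)=0$.
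\end{prop}

\begin{proof}
Only orbits with $yx\ne0$ and $yBx\ne0$ contribute to $\Theta(\Psi_m)$. So \eqref{key} gives $\Theta(\Psi_m)=\Theta(\Psi^\flat_{m-1})$.

Next we show that $\Theta(\Psi^\flat_m)=\Theta(\Psi_m)$ for $m<n$. On both sides only $B$ with distinct eigenvalues occur. Fix $a$, $c$ and such a $B$, and let $E=k[B]$ and $T=E^\times$. Identify columns with $E$ by a cyclic vector, and rows with $E$ by the trace form. Then $\Lambda(B,x,y)=\Lambda(B,1,1)\mu_E(x)\nu_E(y)$, and the regular orbits above $B$ are indexed by $\alpha=xy\in E^\times$. Their contribution to $\Theta(\Psi^\flat_m)$, apart from the factor depending on $c$, is
\begin{equation}\label{class}
\Lambda(B,1,1)\int_{T(\A)\bs G(\A)}\theta_E\big(\Psi_m^\flat((B,\cdot,\cdot),h)\big)\,\kappa(\det h)^{-1}dh .
\end{equation}
The function inside $\theta_E$ and its Fourier transform are both regular at $v$. By Lemma \ref{poisson}(a) we may replace $\Psi_m^\flat$ by $\Psi_m$. We conclude that $\Theta(\Psi)=\Theta(\Psi_0)$.

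We now claim that for all $c$, all $h\in G(\A)$, all $h_1,h_2\in G_m(\A)$ and all \emph{rational} $x,y$,
\begin{equation}\label{null}
\sum_a\sum_{B\in G_m(k)}\Psi_m\big((h_1^{-1}Bh_2,\,h_2^{-1}x,\,yh_1),h\big)=0 .
\end{equation}
For $m=n$ this is the hypothesis. Assume it for $m$. Take $x=e$ and $y=c_me^*$, and replace $h_1,h_2$ by $n(-u)h_1$ and $\bar n(u^*)h_2$, where now $h_1,h_2\in G_{m-1}(\A)$. The terms with $e^*Be=0$ vanish because $\Psi_v$ is good. The other $B$ are uniquely of the form $n(u_0)\diag(B',a_m)\bar n(u_0^*)$. Thus
\[\sum_{a,\,a_m}\ \sum_{B',u_0,u_0^*}\Psi^\flat_{m-1}\big((h_1^{-1}B'h_2,\,h_1^{-1}(u+u_0),\,(u^*+u^*_0)h_2),h\big)=0 .\]
The Fourier coefficients of this periodic function of $(u,u^*)$ give \eqref{null} for $m-1$.

For $m=0$ the claim says that $\sum_a\Psi_0(h)=0$ for all $c$ and $h$. The weights in $\Theta(\Psi_0)$ do not depend on $a$, so $\Theta(\Psi_0)=0$.
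\end{proof}

\subsection{The test function}\label{test}

At a finite place $v$, write $\cO$ for the ring of integers, $\varpi$ for a uniformizer and $q$ for the order of the residue field. Put $J_v=\cO^\times(1+\varpi^2M_n(\cO))$. The next lemma uses characters of congruence subgroups in the manner of Howe and Rodier \cite{Ro}.

\begin{lem}\label{good}
For almost all $v$ there is a good function $f_v(g)\Phi_v(x,y)$ such that $f_v$ is bi-$J_v$-invariant, $\iint\Phi_v=1$, and $f_v$ has non-zero trace on every unramified principal series.
\end{lem}

\begin{proof}
We begin with linear algebra. Consider a quadruple $(B,M,x,y)$ on a vector space $W$, consisting of an automorphism, an endomorphism, a vector and a covector, with $yx\ne0$ and $yBx\ne0$. Let $W'=\ker y$, and let $p$ be the projection to $W'$ along $x$. Define the \emph{successor} of the quadruple, on $W'$, by
\[B'^{-1}=pB^{-1}|_{W'},\quad M'=pM|_{W'},\quad x'=pMBx,\quad y'=yBM|_{W'}.\]
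If $(B,x,y)=\iota_{a,c}(z')$, then $B'$ is the first component of $z'$.

Let $V=\Q[Z]/(Z^n)$, and let $s=\sum s_iZ^i$ and $s'$ be units of $V$. Start with $B_n=g_0=s/s'$, $M_n=Zg_0^{-1}$ and $x_n=1$. Let $y_n(u)$ be the coefficient of $Z^{n-1}$ in $u/s$. Let $F_j$ be the space of polynomials of degree less than $j$. As long as the successors are defined, the one of dimension $m$ has the following form:
\begin{itemize}
\item it lives on $W_m=\bigcap_{i<n-m}\ker(y_nZ^i)=sF_m$, and $V=W_m\oplus F_{n-m}$;
\item $B_m^{-1}$ and $M_m$ are the compressions of $g_0^{-1}$ and $M_n$ along $F_{n-m}$;
\item $x_m\equiv Z^{n-m}$ modulo $F_{n-m}$, and $y_m=y_nZ^{n-m}|_{W_m}$.
\end{itemize}
Indeed, $g_0^{-1}B_mx_m\in Z^{n-m}+F_{n-m}$, so $M_nB_mx_m\in Z^{n-m+1}+F_{n-m+1}$. The argument for $y_m$ is dual, since $Z$ commutes with $g_0$.

Let $A_m(s)$ be the matrix $(s_{n-m+i-j})_{0\le i,j<m}$, with $s_i=0$ for $i<0$. It represents the map $W_m\to V/F_{n-m}$. So all successors are defined if every $A_m(s)$ and $A_m(s')$ is invertible, and then $B_m^{-1}=A_m(s)^{-1}A_m(s')$. Consider the binary forms $P_m=\det A_m(\alpha s+\beta s')$. The matrix $B_m$ has distinct eigenvalues if $P_m$ has non-zero discriminant. Up to a constant, $y_m(X-B_m^{-1})^{-1}x_m$ is the quotient of the characteristic polynomials of $B_{m-1}^{-1}$ and $B_m^{-1}$. Hence $(B_m,x_m,y_m)$ is regular if $P_{m-1}$ and $P_m$ are coprime.

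Each of these conditions is the non-vanishing of a polynomial in $(s,s')$, and none of the polynomials is identically zero. In fact $A_m(Z^{n-m})$ is the identity. For $m<n$, the pair $(Z^{n-m},Z^{n-m-1}+Z^{n-m+1})$ gives the identity and a tridiagonal matrix with distinct eigenvalues. The pair $(Z^{n-m},Z^{n-m-1})$ gives $P_m=\alpha^m$ and $P_{m+1}=\beta^{m+1}$. So we can fix $s,s'$ with integer coefficients satisfying all the conditions. The conditions then hold modulo $\varpi$ for almost all $v$.

Let $\psi_0$ be a character of $k_v$ which is trivial on $\varpi^2\cO$ but not on $\varpi\cO$. Put $f(g)=\psi_0(\tr M_n(g-g_0))$ if $g\equiv g_0\pmod\varpi$, and $f(g)=0$ otherwise. Let $\Phi_v$ be the normalized characteristic function of the residue class of $(x_n,y_n)$. Form the functions $\Psi_{v,m}$ from $f\otimes\Phi_v$.

We claim that each $\Psi_{v,m}(\cdot,h)$, after translation by an element $h_0\in G_m(k_v)$, has the following shape. It is supported where $B\equiv B_m$ and where $x,y$ are non-zero multiples of vectors congruent to $x_m,y_m$. For fixed $(x,y)$ it is a multiple of $\psi_0(\tr M_mB)$ on that residue class.

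This holds for $m=n$. Assume it for $m$, and suppose that the function does not vanish identically at $(x,y)=(e,ce^*)$. Since $y_mx_m$ is a unit, an integral change of basis makes $x_m,y_m$ congruent to unit multiples of $e,e^*$ and puts $h_0$ in $G_{m-1}\times G_1$. Such an $h_0$ only translates and rescales the variables $(B',u,u^*)$, so we may ignore it. Since $y_mB_mx_m$ is a unit, the residue class of $B_m$ is a product of residue classes in $B',u,u^*,a$. Writing $M_m=\left(\begin{smallmatrix}M'&b\\b^*&m_0\end{smallmatrix}\right)$, we have
\[\tr M_mB=\tr M'B'+a(u^*M'u+b^*u+u^*b+m_0).\]
On the residue class of $(u,u^*)$, the second term is affine modulo $\varpi^2$. Its linear part is given by $a(u^*M'+b^*)$ and $a(M'u+b)$. Modulo $\varpi$ these are unit multiples of $y_{m-1}$ and $x_{m-1}$. The Fourier transform in $(u,u^*)$ therefore has the shape claimed for $m-1$; using $\psi_v$ instead of $\psi_0$ only rescales $x$ and $y$. This proves the claim, and so $f\otimes\Phi_v$ is good.

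Finally, $f$ is the translate by $g_0$ of the character $\psi_0(\tr Z(g-1))$ of $1+\varpi M_n(\cO)$. By Mackey theory, the corresponding eigenspace in an unramified principal series has a basis indexed by the complete flags modulo $\varpi$ that are stable under $Z$. There is exactly one such flag. The element $g_0$ preserves this line, so the trace of $f$ is non-zero. Let $f_v$ be the average of $f$ over the central subgroup $\cO^\times$. It is still good, because the conditions on $(s,s')$ are homogeneous.
\end{proof}

Fix such a place $v_1\notin S$ at which $\rho$ is trivial, and add it to $S$.

Let $H=\mathrm{Res}_{K/k}\GL(r)$, embedded in $G$ by our basis of $K$. Let $\Delta_K^+$ be the analogue of $\Delta^+$ over $K$. Let $\gamma\in H(k_v)$ be regular semisimple in $G$, with centralizer $T$. Write $D$ for the discriminant of its characteristic polynomial over $k_v$, and $D^G,D^H$ for its Weyl discriminants. For Schwartz functions $\Psi_v$ on $X_n(k_v)$ and $F_v$ on $H(k_v)\times K_v^r$, put
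\begin{align*}
O^G_v(\gamma)&=|D^G|^{1/2}\nu_v(D)\int_{T_v\bs G_v}\iint\Psi_v(g,x,y)\,\kappa_v(\Delta^+(g,x))\,dx\,dy\,dh,\\
O^H_v(\gamma)&=|D^H|^{1/2}\int_{T_v\bs H_v}\int F_v(g,x)\,\eta_v(\Delta_K^+(g,x))\,dx\,dh,
\end{align*}
where $g=h^{-1}\gamma h$.

We also need the local factor $\cJ_{\tau_v}$ of the Jacquet--Zagier integral \eqref{JZ} below. It is given by $\cJ_{\tau_v}(f\otimes\phi)=\tr(\tau_v(f)A_\phi)$. Here $(A_\phi u,u')$ is the value at $s=1$ of the $\eta$-twisted local Rankin--Selberg integral of $W_u$, $\overline{W}_{u'}$ and $\phi$. By \cite{JS}, this integral converges, and it is non-zero for spherical data. If $\eta_v=1$, it is a non-zero constant times $(u,u')\int\phi$. Under the action of $H_v$, the functional $\cJ_{\tau_v}$ transforms by $\eta_v(\det)|\det|$, as does $O_v^H(\gamma)$.

\begin{lem}\label{v2}
There are a special place $v=v_2$ and functions $\Psi_v$, $F_v$ with the following properties.
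\begin{itemize}
\item[(a)] As functions of $g$, both are bi-invariant under $\cO^\times$ and the principal congruence subgroup of level $\varpi$.
\item[(b)] On their supports $g$ is integral and $x$ is a cyclic vector. Modulo $\varpi$, the characteristic polynomial of $g$ is a product of $r$ distinct linear factors and $r$ distinct irreducible factors of degree $\ell$.
\item[(c)] If $y_j$ is the component of $y$ along an eigenline of $g$ defined over $k_v$, then $\int\Psi_v(g,x,y)\kappa_v(y_j)^{-1}dy_j=0$.
\item[(d)] $O_v^G=O_v^H$, and $\cJ_{\tau_v}(F_v)\ne0$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a special $v$ such that the Satake parameter of $\tau_{w_0}$ has non-zero trace. Such a place exists. Otherwise $r=2$ and the parameters at all the $w_0$ have the form $(\alpha,-\alpha)$ with $|\alpha|=1$. The quotient of the partial $L$-functions of $\tau\times\wt\tau\eta$ and $\tau\times\wt\tau$ would then converge absolutely at $s=1$, forcing $\tau\simeq\tau\otimes\eta$.

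For $i\in\{0,1\}$, let $\Omega$ be the set of $g\in M_n(\cO)$ with $\val\det g=i$ whose characteristic polynomial is as in (b). Then $\Omega\cap H_v=\Omega_0\times\Omega_1$, corresponding to the two places $w_0,w_1$ above $v$. Here $\Omega_0$ consists of the $g\in M_r(\cO)$ with $\val\det g=i$ that have distinct rational eigenvalues modulo $\varpi$. The non-empty set $\Omega_1$ consists of integral invertible matrices with split regular reduction.

Since $\kappa_v\ne1$, some linear combination $u$ of $1_\cO$ and $1_{\varpi\cO}$ satisfies $\int u=1$ and $\int u\kappa_v^{-1}=0$. Put $\Psi_v(g,x,y)=\prod_{j\le r}u(y_j)$ if $g\in\Omega$, $x$ and $y$ are integral, and $\Delta^+(g,x)$ is a unit. Put $\Psi_v=0$ otherwise. Let $F_v$ be a constant times the characteristic function of the set where $g\in\Omega_0\times\Omega_1$, $x$ is integral and $\Delta^+_K(g,x)$ is a unit. Properties (a)--(c) are clear.

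When $D$ is a unit, the integral conjugates of $\gamma$ form a single orbit under the maximal compact subgroup. So $O^G_v$ and $O^H_v$ are both constant on the classes meeting $\Omega_0\times\Omega_1$, and zero elsewhere. We choose the constant in $F_v$ to make them equal; it is non-zero.

It remains to choose $i$ so that $\cJ_{\tau_v}(F_v)\ne0$. Consider the open set where $g$ is regular and split over $K_v$. On it, equivariant distributions correspond to $T_v$-equivariant distributions on $T_v^{\rm reg}\times K_v^r$. By the uniqueness of Tate's functionals, they factor through the integrals $O_v^H$. So, up to a non-zero factor, we may replace $F_v$ by $1_{\Omega_0\times\Omega_1}\otimes\phi$, where $\phi$ is the characteristic function of the integral vectors. At $w_1$ we get a non-zero multiple of $\tr\tau_{w_1}(1_{\Omega_1})=r!\,\mathrm{vol}(\Omega_1)$. If $r=1$ we take $i=0$ and are done.

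Let $r=2$, and work at $w_0$. The operator $A_\phi$ commutes with $\GL(2,\cO)$. It acts by scalars $a_0\ne0$ and $a_1$ on the trivial and Steinberg types, which make up the vectors of level $\varpi$. For $i=0$ we obtain $\mathrm{vol}(\Omega_0)(a_0+a_1)$.

For $i=1$, let $I$ be the Iwahori subgroup and $j=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. Then $\Omega_0$ is the double coset $\GL(2,\cO)j\GL(2,\cO)$ with the $q+1$ conjugates of $jI$ removed. The Hecke eigenvalue $\lambda_0$ of this double coset is non-zero by the choice of $v$. On the two-dimensional space of $I$-fixed vectors, $j$ has trace zero and its spherical diagonal entry is $\lambda_0/(q+1)$. So we obtain
\[\lambda_0a_0-\frac{\lambda_0(a_0-a_1)}{q+1}=\frac{\lambda_0(qa_0+a_1)}{q+1}.\]
Since $a_0\ne0$, at least one of $a_0+a_1$ and $qa_0+a_1$ is non-zero.
\end{proof}

Put $\Sigma=\{v_1,v_2\}$ and $J=J_{v_1}\times J_{v_2}$. For $f\in\cS(G(\A))$ write $\cK_f(h_1,h_2)=\sum_{\gamma\in G(k)}f(h_1^{-1}\gamma h_2)$.

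\begin{lem}\label{mult}
There is a function $f^\Sigma\in\cS(G(\A^\Sigma))$, spherical outside $S$, such that $\tr\sigma^\Sigma(f^\Sigma)\ne0$ and $\cK_{1_J\otimes f^\Sigma}=0$.
\end{lem}

\begin{proof}
We use \cite[Theorems 1.1 and 3.6]{BLZZ}. Fix a level, and let $\sigma$ be an irreducible admissible representation with unitary automorphic central character $\omega_\sigma$. Assume that $\sigma$ is not nearly equivalent to a constituent of a representation induced from a cuspidal representation of a proper Levi subgroup. The theorem provides a multiplier of the Schwartz algebra of that level, which acts at the archimedean places and by spherical Hecke operators outside a given finite set. It leaves $\sigma(f)$ unchanged, and it makes $f$ map $L^2(G(k)\bs G(\A),\omega_\sigma)$ into the cusp forms nearly equivalent to $\sigma$.

For our $\sigma$ the hypothesis holds, and there are no such cusp forms. So we obtain $f_1^\Sigma$ with $\tr\sigma^\Sigma(f_1^\Sigma)\ne0$ such that $1_J\otimes f_1^\Sigma$ acts as zero on this $L^2$-space.

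It remains to remove the central character. Take an $\R_{>0}$-invariant continuous function $\beta\ge0$ on $(\A^\Sigma)^\times$, compactly supported modulo $\R_{>0}$, whose translates by the elements of $k^\times$ that are units at $\Sigma$ sum to $1$. Take a non-zero $\beta_0\ge0$ in $C_c^\infty(\R_{>0})$, and put
\[f^\Sigma(g)=\beta_0(|\det g|)\int\beta(z)\,\omega_\sigma(z)f_1^\Sigma(zg)\,dz .\]
Then $\cK_{1_J\otimes f^\Sigma}$ is a multiple of $\beta_0(|\det h_1^{-1}h_2|)$ times the kernel of $1_J\otimes f_1^\Sigma$ on the space above, so it vanishes. Also $\sigma^\Sigma(f^\Sigma)$ is a positive multiple of $\sigma^\Sigma(f_1^\Sigma)$.
\end{proof}

Put $f=f_{v_1}\otimes f^\Sigma$, a function on the group away from $v_2$. For $v\in S\setminus\{v_1\}$ let $\Phi_v(x,y)$ be any Schwartz function of integral $1$. For the remaining $v\ne v_2$ outside $S$, let $\Phi_v$ be the normalized characteristic function of the integral points. Our test function is $\Psi=\Psi_{v_2}\otimes(f\otimes\Phi)$.

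On $H$ we take $F=F_{v_2}\otimes(f^H\otimes\phi)$, where $\phi$ has integral $1$ at each place and is a multiple of the characteristic function of the integral points outside $S$. The linear map $f\mapsto f^H$ is defined locally. For $v\in S$, the group $H_v$ is a Levi subgroup of $G_v$, and we take the normalized constant term. For $v\notin S$, we take the homomorphism of spherical Hecke algebras dual to induction of parameters. We write $f$ as a finite sum of pure tensors, treating the archimedean places together, and extend the local identities below by linearity.

\subsection{The limit}

Consider the Jacquet--Zagier integral
\begin{equation}\label{JZ}
I(s)=\int_{H(k)\bs H(\A)}\ \sum_{\gamma\in H(k)}\sum_{x\in K^r}F(h^{-1}\gamma h,h^{-1}x)\,\eta(\det h)^{-1}|\det h|^{-s}dh .
\end{equation}

\begin{prop}\label{limit}
The integral $I(s)$ converges for $s>1$ and tends to $0$ as $s\to1$.
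\end{prop}

\begin{proof}
For $0<\lambda\le1$, embedded diagonally in $k_\infty$, put $\Psi_\lambda(g,x,y)=\lambda^{n[k:\Q]}\Psi(g,x,\lambda y)$. As a function of $g$ this is bi-$J$-invariant at $\Sigma$. So Lemma \ref{mult} and Proposition \ref{vanish} give $\Theta(\Psi_\lambda)=0$. We show that $\lim_{\lambda\to0}\Theta(\Psi_\lambda)=\lim_{s\to1}I(s)$.

\emph{The classes that survive.} By Lemma \ref{v2}(b), only regular semisimple classes $\gamma$ occur in $\Theta(\Psi_\lambda)$. Each contributes an integral of the form \eqref{class}, with $E=k[\gamma]=\prod E_i$, and with the function $\varphi_\lambda=\Psi_\lambda((\gamma,\cdot,\cdot)\cdot h)$ inside $\theta_E$. Note that $\hat\varphi_\lambda(x,y)=\hat\varphi_1(\lambda^{-1}x,y)$.

Suppose that some $\rho_{E_i}$ is irreducible. Apply Lemma \ref{poisson}(a) to that factor. The resulting sum decays faster than any power of $\lambda$, while the other factors grow at most polynomially in $\lambda^{-1}$. So $\theta_E(\varphi_\lambda)\to0$.

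Suppose instead that every $\rho_{E_i}$ is reducible. Then the image $\Gamma_i\subset\Gamma$ of the Galois group of $E_i$ is cyclic. The Frobenius at $v_2$ has one fixed point on $\Gamma/\Gamma_i$ if $\Gamma_i$ is conjugate to $C$, and none otherwise. So the number of places of $E_i$ of degree one above $v_2$ is at most $[E_i:k]/d$ in the first case, and zero in the second. By Lemma \ref{v2}(b) the total is $r=n/d$. Hence every $\Gamma_i$ is conjugate to $C$, and every $E_i$ has a place of degree one above $v_2$. In particular each $E_i$ admits a unique embedding of $K$ and does not contain $L$, and $\gamma$ comes from a unique class in $H(k)$.

Now apply Lemma \ref{poisson}(b) to each factor; $\varphi_\lambda$ is regular at $v_1$. The terms involving a dual sum tend to $0$. The other terms do not depend on $\lambda$. Those involving some $b'_{E_i}$ vanish by Lemma \ref{v2}(c). So $\theta_E(\varphi_\lambda)\to(\bigotimes_ib_{E_i})(\varphi_1)$.

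\emph{Uniformity.} We must pass to the limit under the sum over $\gamma$ and the integral over $h$. Take $\gamma$ to be a companion matrix, and put $g=h^{-1}\gamma h$. The elements of $T(\A)h$ are the inverses of the matrices $(u,gu,\dots,g^{n-1}u)$, with $u$ an adelic cyclic vector for $g$. By the Nullstellensatz, a power of $D$ lies in the ideal generated by finitely many polynomials $\Delta^+(g,u)$ with $u\in\mathbb Z^n$. Since $D\in k^\times$, we can therefore choose $h$ in its coset so that $Q=\|\gamma\|\,\|h\|$ is bounded by a power of $\|g\|$.

Use coordinates given by power bases of the $E_i$. Then $\varphi_1$ has level at most a power of $Q$, and its seminorms decay faster than any power of $Q$. The trivial estimates for the sums $\theta_{E_i}$, by counting lattice points, are polynomial in the level and in $\|\gamma\|$. The same is true for $b_{E_i}$, which is a partial $L$-value at $1$ of the non-trivial character $\eta_{E_i}$ times absolutely convergent local integrals. So $\theta_E(\varphi_\lambda)$ decays faster than any power of $Q$, uniformly in $\lambda$. The normalization of the measure on $T(\A)$ costs only a power of $\|\gamma\|$, and dominated convergence applies.

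Since $\Delta^+(\gamma,1)\Delta^-(\gamma,1)=D$, we have $\Lambda(\gamma,1,1)=\nu(D)\kappa(\Delta^+(\gamma,1))$. Using $\kappa_E=\eta_E$ and changing variables by $h$, we obtain
\begin{equation}\label{geom}
0=\sum_\gamma L(1,\eta_E)\prod_v\frac{\zeta_{E,v}(1)}{L_v(1,\eta_E)}\,O_v^G(\gamma).
\end{equation}
Here $\gamma$ runs over the classes of $H(k)$ allowed by Lemma \ref{v2}(b), and the zeta and $L$-factors are taken at the finite places only.

In \eqref{JZ} only these $\gamma$, and only cyclic $x$, occur. Unfolding gives a sum over $\gamma$ of integrals, over $T(\A)\bs H(\A)$, of Tate integrals for $\eta_E$. The same bounds show that it converges absolutely for $s>1$, and that we may let $s\to1$ term by term. The limit is the right side of \eqref{geom} with $O_v^H$ in place of $O_v^G$.

\emph{Comparison.} For $v\in S$ we have $O^G_v=O_v^H$ by parabolic descent, since $\mu_v=\nu_v=1$. At $v_2$ this equality is Lemma \ref{v2}(d).

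Let $p_1,\dots,p_d$ be the conjugates of the characteristic polynomial of $\gamma$ over $K$. Let $D_K$ be the discriminant of that polynomial, and $r_{ij}$ the resultant of $p_i$ and $p_j$. Let $\delta$ be the determinant of the conjugates of our basis of $K$. By the Vandermonde formula,
\[\Delta^+(\gamma,x)=R\cdot N_{K/k}\Delta_K^+(\gamma,x),\qquad D=R^2\delta^{2r}N_{K/k}D_K,\]
where $R=\pm\delta^{-r}\prod_{i<j}r_{ij}\in k^\times$. For $v\notin S$ put $s_v=\prod(-1)^{\val r_{ij}}$, where $\{i,j\}$ runs over the Frobenius orbits of length two. We claim that for $v\notin S$,
\begin{equation}\label{FL}
O_v^G(\gamma)=\nu_v(D)\,\kappa_v(R)\,s_v\,O^H_v(\gamma).
\end{equation}
At $v_2$ all three factors are $1$, because $D$ is a unit. So let $v\ne v_2$.

Take a parabolic subgroup with Levi factor $\prod_{w\mid v}\GL_{k_v}(K_w^r)$. If $v$ is special, choose it so that it stabilizes $\bigoplus_{w\ne w_0}K_w^r$. Write $h=muk$ in the Iwasawa decomposition. The inner integral in $O_v^G$ is $\kappa_v(R)\kappa_v(\det m)^{-1}$ times the mean of $\eta_v(\Delta_K^+(\gamma,x))$ over $x\in mu\cO^n$. This mean is $1$ if $v$ is not special. If $v$ is special, the function being averaged depends only on $x_{w_0}$, which is equidistributed in $m_{w_0}\cO^r$. Together with $\kappa_v(\det m_{w_0})^{-1}$, the mean is then the inner integral of $O^H_v$. In both cases the weight is independent of $u$, so parabolic descent applies.

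At each place $w\ne w_0$ we are left with a $\kappa_v^{-1}$-twisted orbital integral on $\GL_{k_v}(K_w^r)$, and $K_w$ is the unramified extension cut out by $\kappa_v$. We use the fundamental lemma for automorphic induction (\cite{Wa}; see also \cite{HH}). It says that the normalized twisted orbital integral of a spherical function equals the normalized orbital integral of its image on $\GL(r,K_w)$, up to a sign. The sign is $1$ if $[K_w:k_v]$ is odd. It is $(-1)^{\val r_{ij}}$ if $w$ has degree two and corresponds to $\{i,j\}$. This proves \eqref{FL}.

By \eqref{chars}, $\nu(D)\kappa(R)=\chi(D_K)\,(\det\rho)(R)\,\nu(\delta^{2r})$. The first two factors are $1$ by automorphy. The third is $1$ because $\delta^2$ is a unit outside $S$. It remains to see that $\prod_vs_v=1$.

If $\Gamma=S_3$, let $K$ be the fixed field of $(23)$. Then $r_{23}\delta^{-r}\in K^\times$, and $\prod s_v=\eta(r_{23}\delta^{-r})=1$.

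If $\Gamma=A_4$, then $u=r_{12}r_{34}$ lies in $k_0^\times$. Let $\varepsilon$ be the quadratic character of $k_0$ attached to the fixed field of $(13)(24)$. It is trivial above $v$ unless the Frobenius of $v$ is an involution. In that case $k_0$ has three places above $v$, with Frobenius elements $(12)(34)$, $(13)(24)$ and $(14)(23)$. At the first, the local value of $\varepsilon(u)$ is $s_v$. At the second, $\varepsilon$ is trivial. At the third, $\val r_{12}=\val r_{34}$, so the local value is $1$. Hence $\prod s_v=\varepsilon(u)=1$.
\end{proof}

\subsection{Proof of Proposition \ref{AI}}\label{end}

We expand \eqref{JZ} spectrally. Write $F_{v_2}$ as a finite sum of pure tensors whose factors in $g$ have the invariance of Lemma \ref{v2}(a).

Suppose first that $r=2$. We claim that the resulting functions on $H(\A)$ act as zero on the non-cuspidal spectrum, and on the cuspidal $\tau'$ with $\tau'\simeq\tau'\otimes\eta$. Let $\tau'$ be such a cuspidal representation, or be induced from two unitary Hecke characters. Then $\AI(\tau')$ exists, by cyclic induction or by the case $r=1$. We may assume that $\tau'$ is unramified outside $S\cup\{v_2\}$ and is not killed by the components at $\Sigma$. By Lemma \ref{local}, $\AI(\tau')$ agrees with $\sigma(\tau')$ away from $v_2$.

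The operator $\tau'_v(f_v^H)$, for $v\in S$, is the integral over the diagonal of the kernel of $\sigma(\tau')_v(f_v)$. So it vanishes whenever the latter operator does. In particular $\AI(\tau')$ has $J_{v_1}$-fixed vectors. At $v_2$ the parameter of $\tau'$ is tame. So is that of $\AI(\tau')$, as we see after the unramified base change to $k_0$. Its central character is trivial on $\cO^\times$, so it has $J_{v_2}$-fixed vectors. Since $\cK_{1_J\otimes f^\Sigma}=0$, the function $1_J\otimes f^\Sigma$ kills every automorphic form. Hence $f^\Sigma$ kills $\sigma(\tau')^\Sigma$, and $f^H$ kills $\tau'$. By analytic continuation in the inducing characters, the one-dimensional representations are killed too. This proves the claim.

Thus for $r=1$ or $2$ the kernel in \eqref{JZ} is cuspidal. Its spectral expansion converges absolutely with rapid decay, and we may integrate it term by term against the mirabolic Eisenstein series. Write $\tau'_t=\tau'\otimes|\det|^{it}$. Rankin--Selberg theory and Proposition \ref{limit} give the absolutely convergent identity
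\begin{equation}\label{spec}
\sum_{\tau'}c(\tau')\int_\R\tr\sigma(\tau'_t)^{v_2}(f)\ \cJ_{\tau'_{t,v_2}}(F_{v_2})\,dt=0 .
\end{equation}
The sum is over unitary cuspidal $\tau'\not\simeq\tau'\otimes\eta$, modulo the twists $\tau'_t$. The constant $c(\tau')$ is a non-zero multiple of the value at $s=1$ of the $\eta$-twisted partial Rankin--Selberg $L$-function of $\tau'$ and $\wt\tau'$. It is non-zero by \cite{Sh}.

We may convolve $f^\Sigma$ with any spherical Hecke operator outside $S\cup\{v_2\}$, since this preserves the vanishing of the kernel. The left side of \eqref{spec} defines a finite measure on a compact space of families of Satake parameters of $G$. By the Stone--Weierstrass theorem, this measure is zero.

Now $\sigma(\tau)$ determines $\tau$. Indeed, suppose that $\sigma(\tau')$ and $\sigma(\tau)$ agree almost everywhere. If $\eta(\mathrm{Frob}_w^j)\ne1$, then $w$ is the place $w_0$ above a special $v$, and the trace of $\mathrm{Frob}_v^j$ on the induced parameter is the trace of $\mathrm{Frob}_w^j$ on the parameter of $\tau$. So $\tau$ and $\tau'$ have the same traces on these elements, and $\langle\tau-\tau\otimes\eta,\tau-\tau'\rangle=0$. This reads $\langle\tau,\tau'\rangle=1+\langle\tau\otimes\eta,\tau'\rangle$, whence $\tau'\simeq\tau$.

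Restrict the measure to the curve $t\mapsto\sigma(\tau_t)$. We find that the integrand attached to $\tau$ vanishes for almost all $t$, and hence by continuity for $t=0$. This contradicts Lemmas \ref{good}, \ref{v2}(d) and \ref{mult}. Proposition \ref{AI} is proved. \qed

\subsection{Base change}\label{bc}

\begin{prop}\label{BC}
Let $[K:k]\le4$ and $m\le4$. Every unitary isobaric representation $\Pi$ of $\GL(m,\A)$ has a base change to $K$.
\end{prop}

\begin{proof}
Towers of cyclic extensions are covered by \cite{AC}. There remain the cubic extensions with group $S_3$, and the quartic ones with group $A_4$ or $S_4$.

\emph{The groups $S_3$ and $A_4$.} We may assume $m=4$. Indeed, we can add $4-m$ trivial characters to $\Pi$. They reappear as summands of the base change, because the partial $L$-function of $\Pi\times\AI(1)$ does not vanish at $s=1$.

Let $S$ be a finite set containing the archimedean places, the places ramified for $\Pi$ or $L$, and at least one finite place. We first construct $\Pi_K$ with the right components outside $S$. Apply Lemma \ref{descent} to $L/K$, using the composita of $K$ with extensions of $k$ chosen as in Section \ref{red}. This allows us to assume that $S$ splits completely in $L$.

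Let $\Pi^*$ be the tensor product of the local base changes of $\Pi$. Fix a unitary Hecke character $\xi$ of $K$ which is highly ramified at the finite places above $S$. Let $\tau$ be a unitary cuspidal representation of rank at most two such that $\tau\otimes\xi^{-1}$ is unramified at those places. Then
\[L(s,\Pi^*\times\tau)=L(s,\Pi\times\AI(\tau)),\]
and the same holds for the contragredients and the global $\epsilon$-factors. This follows from Lemma \ref{local}: at $v\in S$ we have $\AI(\tau)_v\simeq\sigma(\tau)_v$, and at $v\notin S$ the representation $\Pi_v$ is unramified, so the local factors are products of standard ones.

By the choice of $\xi$, no constituent of $\AI(\tau)$ is a twist by $|\det|^{it}$ of a constituent of $\wt\Pi$. So these $L$-functions are entire, are bounded in vertical strips \cite{GS}, and satisfy the functional equation. These are the hypotheses of the converse theorem of \cite{CPS} for $\Pi^*\otimes\xi$. It gives an automorphic representation $\Pi_K$ which agrees with $\Pi^*$ outside $S$. Its base change to $L$ is $\Pi_L$, so it is unitary isobaric. By varying $S$ we obtain all the unramified places.

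We return to the original field $k$ and check the archimedean places. Since $(\Pi_K)_L=\Pi_L$, there is something to prove only for real places $w$ and $\Gamma=S_3$. There the parameters of $\Pi_{K,w}$ and $\Pi^*_w$ differ by a virtual representation $\sum_tm_{w,t}(|\cdot|^t-\mathrm{sgn}|\cdot|^t)$. Take $\xi$ of finite order, highly ramified at the finite places above $S$, with arbitrary signs at the real places. By \cite{JPSS1}, $\AI(\xi)$ has the induced parameter at every place. Compare the functional equations of $\Pi_K\otimes\xi$ and $\Pi\times\AI(\xi)$ as in Lemma \ref{local}. This gives
\[\prod_w\prod_t\big(\Gamma_\R(s+t)/\Gamma_\R(s+t+1)\big)^{\xi_w(-1)m_{w,t}}=1 .\]
Varying the signs isolates each $w$. Looking at the rightmost zero or pole then shows that all $m_{w,t}$ vanish.

\emph{The group $S_4$.} We may assume that $\Pi$ is cuspidal. Let $L$ be the Galois closure, with quadratic subfield $k_2$ and a cubic subfield $k_3$. Put $K_i=Kk_i$. Let $\varepsilon$ denote the character of $k_2/k$, and also its restrictions. The extension $K_2/k_2$ is quartic with group $A_4$, and $K_3/k_3$ is a tower of quadratic extensions. So $\Pi_{K_2}$ and $\Pi_{K_3}$ exist. The extension $L/K$ has group $S_3$, with quadratic subfield $K_2$ and cubic subfield $K_3$.

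Let $P$ be a descent of $\Pi_{K_2}$ to $K$. Then $P_{K_3}$ and $\Pi_{K_3}$ have the same base change to $L$. Their difference is therefore a sum of terms $\tau\varepsilon-\tau$, where $\tau_L$ is a cuspidal constituent of $\Pi_L$. We claim that each such term is the base change of a difference $\tau_0\varepsilon-\tau_0$ over $K$.

Suppose that $\tau_L$ is invariant under $\Gal(L/K_2)$. It has three descents to $K_2$, and one of them is fixed by $\Gal(K_2/K)$. This one descends to some $\tau_0$ over $K$. The base change of $\tau_0$ to $K_3$ is $\tau$ or $\tau\varepsilon$, and after a twist it is $\tau$. Suppose instead that $\tau_L$ is not invariant. Then its three conjugates occur in $\Pi_L$, so $\tau$ is a character. We take $\tau_0=\AI(\tau)$, whose base change to $K_3$ is the sum of $\tau$ and a representation induced from $L$. This proves the claim.

Adding these differences to $P$, we obtain an integral combination $Q$ of unitary cuspidal representations whose base changes are $\Pi_{K_2}$ and $\Pi_{K_3}$. Every archimedean or unramified place of $K$ has a place of degree one above it in $K_2$ or in $K_3$. So $Q$ has the required local parameters. It remains to show that its coefficients are non-negative.

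The sum $Q+Q\varepsilon=P+P\varepsilon$ has non-negative coefficients. So if $\tau$ has a negative coefficient in $Q$, then $\tau\varepsilon$ has a positive one, and $\langle Q-Q\varepsilon,Q-Q\varepsilon\rangle\ge8$. On the other hand, the logarithm of the partial Rankin--Selberg $L$-function of $\Pi-\Pi\varepsilon$ with its dual is a Dirichlet series with non-negative coefficients. It is supported on the powers of Frobenius elements that are odd in $S_4$. Passing to $K$ multiplies each coefficient by the number of fixed points of this odd permutation, which is at most $2$. Hence
\[\langle Q-Q\varepsilon,Q-Q\varepsilon\rangle\le2\langle\Pi-\Pi\varepsilon,\Pi-\Pi\varepsilon\rangle\le4 .\]
This is a contradiction, so $Q$ is the required base change.
\end{proof}

Suppose that $K/k$ is non-normal of degree $3$ or $4$ and has no intermediate field. Then
\begin{equation}\label{res}
\Ind_K^k1=1\oplus\Ind_{k_1}^k\xi_1 .
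\end{equation}
In degree $3$, $k_1$ is the quadratic resolvent field and $\xi_1$ is a cubic character. In degree $4$, $k_1$ is the cubic resolvent field and $\xi_1$ is a quadratic character. We can now state our main result.

\begin{thm}\label{main}
Let $K/k$ be an extension of degree at most four, or more generally a tower in which each step is cyclic or has degree at most four. Let $\pi$ be a globally generic unitary cuspidal representation of $\GSp(4,\A_k)$, and let $\omega$ be its central character.
\begin{itemize}
\item[(a)] There is a unique transfer $\Pi_K$ of $\pi$ to $\GL(4,\A_K)$. It is an isobaric sum of unitary cuspidal representations, and it is generic at every place.
\item[(b)] The central character of $\Pi_K$ is $\omega_K^2$, and $\Pi_K\simeq\wt\Pi_K\otimes\omega_K$.
\item[(c)] Let $K/k$ be as in \eqref{res}. Then $\Pi_K$ is cuspidal if and only if $\pi$ is not a Weil lifting from $\mathrm{GSO}(4,\A_k)$ and the representations $\Pi_{k_1}$ and $\Pi_{k_1}\otimes\xi_1$ have no cuspidal constituent in common.
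\end{itemize}
\end{thm}

\begin{proof}
Let $\Pi$ be the transfer of $\pi$ to $\GL(4,\A_k)$. By \cite[Theorem 2.4]{AS} it is unitary isobaric, and it is cuspidal exactly when $\pi$ is not a Weil lifting. By \cite[\S12]{GT} it has the right parameter at every place. Apply Proposition \ref{BC} or cyclic base change at each step of the tower. This gives a unitary isobaric $\Pi_K$, which is alone in its near equivalence class. So (a) holds. Part (b) holds at almost all places, and hence everywhere. Finally, \eqref{res} gives
\[\langle\Pi_K,\Pi_K\rangle=\langle\Pi,\Pi\rangle+\langle\Pi_{k_1}\otimes\xi_1,\Pi_{k_1}\rangle ,\]
which proves (c).
\end{proof}

\section{Applications}\label{apps}

In this section $K/k$ is as in Theorem \ref{main}.

\subsection{Base change for $\GSp(4)$}

\begin{thm}
Let $\pi$ be as in Theorem \ref{main}, and assume that $\Pi_K$ is cuspidal. Then $\Pi_K$ is the transfer of a globally generic cuspidal representation $\pi_K$ of $\GSp(4,\A_K)$ with central character $\omega_K$.
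\end{thm}

\begin{proof}
By \cite[\S12]{GT}, a cuspidal representation $\Pi$ of $\GL(4)$ is the transfer of a globally generic cuspidal representation with central character $\omega$ if and only if $L^S(s,\wedge^2\Pi\otimes\omega^{-1})$ has a pole at $s=1$. The transfers to the intermediate fields of the tower are cuspidal. So we may assume that $K/k$ is cyclic or as in \eqref{res}. Then $\Ind_K^k1-1$ corresponds to a unitary isobaric representation $P$, and
\[L^S(s,\wedge^2\Pi_K\otimes\omega_K^{-1})=L^S(s,\wedge^2\Pi\otimes\omega^{-1})\,L^S(s,(\wedge^2\Pi\otimes\omega^{-1})\times P).\]
The first factor on the right has a pole at $s=1$. The second does not vanish there, by \cite{Sh} and because $\wedge^2\Pi$ is unitary isobaric \cite{Kim}.
\end{proof}

\subsection{Non-generic representations}

\begin{cor}
Every cuspidal representation of $\GSp(4,\A_k)$, generic or not, has a transfer to $\GL(4,\A_K)$ in the weak sense, that is, at almost all places.
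\end{cor}

\begin{proof}
By \cite{CFK}, applied to $\mathrm{GSpin}(5)$, there is an isobaric weak transfer to $\GL(4,\A_k)$. Its constituents are twists of unitary cuspidal representations of rank at most four. Apply Proposition \ref{BC} and cyclic base change to each of them.
\end{proof}

\subsection{Twisted spinor $L$-functions}

\begin{cor}
Let $\pi$ be as in Theorem \ref{main}, and let $\tau$ be a unitary cuspidal representation of $\GL(m,\A_K)$, with $m$ arbitrary. The partial spinor $L$-function of $\pi$ over $K$, twisted by $\tau$, is meromorphic on $\C$ and has no zeros in $\Re s\ge1$. When it is completed with the local factors of $\Pi_K\times\tau$, it satisfies the usual functional equation. The completed function is entire if $m\ge5$, or if $\Pi_K$ is cuspidal and $m\ne4$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, it is the product of the Rankin--Selberg $L$-functions of $\tau$ with the cuspidal constituents of $\Pi_K$.
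\end{proof}

\end{document}
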